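\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\newcommand{\D}{\mathbf{D}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hm}{hm}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}
\title{\bf Bounded attracting Fatou components are quasidisks, unless a parabolic point or a recurrent critical point lies on the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Roesch and Yin proved that the bounded attracting and parabolic Fatou components of a polynomial are Jordan domains. We determine exactly which of them are John domains and which are quasidisks, with no assumption on the critical orbits. The same criterion holds for the Jordan basins of every rational map.
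\end{abstract}

\section{Introduction}

The Fatou components of a polynomial are of very unequal regularity. The boundary of the unbounded one need not be locally connected. In contrast, Roesch and Yin \cite{RY} proved that a bounded one is a Jordan domain, provided that it is not eventually mapped to a Siegel disk. In this article we find exactly when this topological conclusion can be upgraded to a geometric one.

Write $\delta_V(z)=\dist(z,\partial V)$ for a domain $V$. A (twisted) \emph{$\kappa$-cone} in $V$ with \emph{vertex} $y\in\overline V$, where $0<\kappa\le1$, is a path $\gamma$ such that
$$\gamma(0)=y,\qquad \gamma((0,1])\subset V,\qquad \delta_V(\gamma(t))\ge\kappa\diam\gamma([0,t])\quad(0\le t\le1).$$
One calls $V$ a \emph{John domain} if, for some $\kappa$ and some $z_0\in V$, every point of $\overline V$ is the vertex of a $\kappa$-cone ending at $z_0$. (On the sphere, use the spherical metric.) By Ahlfors' criterion, a bounded Jordan domain is a \emph{quasidisk} if and only if, for some $C$, any two boundary points $a,b$ bound an arc of diameter at most $C|a-b|$. Quasidisks are John domains. See \cite[Chapter 5]{Po}.

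Let $U$ be a periodic attracting or parabolic Fatou component. Let $p\in\overline U$ be the fixed point of the return map which attracts $U$, and let $\omega(y)$ denote the $\omega$-limit set of $y$ under the return map. We denote by $\E(U)$ the finite subset of $\partial U$ formed by
\begin{itemize}
\item the critical points $c$ of the return map which are \emph{recurrent}, that is $c\in\omega(c)$;
\item the parabolic periodic points other than $p$.
\end{itemize}
Let $V$ be a Fatou component eventually mapped onto $U$. A point $y\in\partial V$ is a \emph{cusp} of $V$ if $p$ is parabolic with a single petal and some iterate $F$ satisfies $F(V)=U$, $F(y)=p$ and $F'(y)\ne0$. In the attracting case there are no cusps.

\begin{thm}\label{th:poly}
Let $f$ be a polynomial and $V$ a bounded Fatou component, mapped by an iterate $F$ onto a periodic attracting or parabolic component $U$. Then:
\begin{enumerate}
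\item $V$ is a John domain if and only if $\E(U)=\emptyset$;
\item $V$ is a quasidisk if and only if $\E(U)=\emptyset$ and $V$ has no cusp;
\item a point $y\in\partial V$ is the vertex of a cone in $V$ if and only if $\omega(F(y))\cap\E(U)=\emptyset$.
\end{enumerate}
\end{thm}

Siegel disks have to be left out: they can be quasidisks with a recurrent critical point on the boundary (see \cite{Mih}).

Carleson, Jones and Yoccoz \cite{CJY} proved that the basin of infinity is a John domain exactly when the polynomial is semi-hyperbolic, and that the bounded components are then John domains too. Mihalache \cite{Mih} extended the sufficiency to rational maps. Rivera-Letelier \cite{RL} extended the equivalence to rational maps with a completely invariant attracting basin. For McMullen maps, Qiu, Wang and Yin \cite{QWY} showed that the boundary of the immediate basin of infinity, when connected, is a quasicircle if it contains no parabolic point and no recurrent critical point. For geometrically finite rational maps, Luo and Ntalampekos \cite{LN} characterized the quasidisks by the two parabolic conditions which reappear in Theorem~\ref{th:poly}. For arbitrary polynomials, Gao, Zeng and Zheng \cite{GZZ} showed that $\partial V$ has zero area.

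In Theorem~\ref{th:poly} the component is in general not completely invariant, and the critical points outside $\partial U$ are unrestricted: they may be recurrent and accumulate on $\partial U$. Our proof uses polynomials only through the theorem of Roesch and Yin, so it also describes all the periodic attracting or parabolic quasidisks of rational maps.

\begin{thm}\label{th:rat}
A periodic attracting or parabolic Fatou component $U$ of a rational map is a quasidisk if and only if it is a Jordan domain, $\E(U)=\emptyset$, and $p$ is not a parabolic point with a single petal.
\end{thm}

\begin{cor}\label{c:dich}
Let $U$ be a bounded periodic attracting or parabolic Fatou component of a polynomial. Either $U$ is a John domain, or the vertices of cones form a subset of $\partial U$ which is dense, meagre and of harmonic measure zero in $U$.
\end{cor}

\subsection{Overview}
These statements follow from two theorems on rational maps.

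\begin{thm}\label{th:nec}
Let $U$ be a periodic Fatou component of a rational map. Assume that $U$ is either attracting, or parabolic and simply connected with locally connected boundary. If $y\in\partial U$ is the vertex of a cone in $U$, then $\omega(y)\cap\E(U)=\emptyset$.
\end{thm}

\begin{thm}\label{th:suf}
Let $V$ be a Fatou component of a rational map, mapped by an iterate $F$ onto a periodic attracting or parabolic component $U$. Assume that $U$ and $V$ are bounded Jordan domains. Let $Y\subset\partial U\setminus\E(U)$ be compact and forward invariant under the return map.
\begin{enumerate}
\item For some $\kappa>0$, the hyperbolic geodesics joining the points of $\partial V\cap F^{-1}(Y)$ to a fixed base point of $V$ are $\kappa$-cones.
\item If $V$ has no cusp, there is $C$ such that $\diam I\le C|a-b|$ for every small enough arc $I\subset\partial V$ with endpoints $a,b$ which meets $F^{-1}(Y)$.
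\item If $V$ has a cusp, it is not a quasidisk.
\end{enumerate}
\end{thm}

By Theorem~\ref{th:nec}, an attracting John component of any connectivity has $\E(U)=\emptyset$. We prove the converse only for Jordan domains; we do not settle it for the other components of rational maps.

\begin{lem}
Theorems~\ref{th:nec} and~\ref{th:suf} imply Theorems~\ref{th:poly} and~\ref{th:rat} and Corollary~\ref{c:dich}.
\end{lem}
\begin{proof}
We prove the three assertions of Theorem~\ref{th:poly} for any rational map such that $U$ and $V$ are Jordan domains. (A M\"obius change of coordinate makes them bounded.) This gives Theorem~\ref{th:poly} by \cite{RY}, and Theorem~\ref{th:rat} by taking $V=U$.

Let $\gamma$ be a cone at $y\in\partial V$ and $m$ the local degree of $F$ at $y$. For $z\in V$ near $y$, the map $F$ is univalent on a disk about $z$ of radius comparable to $\delta_V(z)$, and $|F'(z)|\asymp|z-y|^{m-1}$. By Koebe's theorem, $\delta_U(F(z))\ge \mathrm{const}\cdot\delta_V(z)^m$. Also $\diam F(\gamma([0,t]))\le \mathrm{const}\cdot(\diam\gamma([0,t]))^m$. So an initial part of $F\circ\gamma$ is a cone in $U$, and Theorem~\ref{th:nec} gives $\omega(F(y))\cap\E(U)=\emptyset$. Conversely, assume this last condition. Since $e\in\omega(e)$ for every $e\in\E(U)$, the closure $Y$ of the orbit of $F(y)$ avoids $\E(U)$, and Theorem~\ref{th:suf} gives a cone at $y$. This proves assertion 3.

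If $V$ is a John domain, assertion 3 applied to the preimages of $\E(U)$ shows that $\E(U)$ is empty. The rest of assertions 1 and 2 is Theorem~\ref{th:suf} with $Y=\partial U$.

Finally, the return map on $\partial U$ is conjugate to $z\mapsto z^d$ on the circle (see Section~\ref{s:nonrec}). Periodic points outside $\E(U)$ are dense, and they are vertices of cones. If $\E(U)\neq\emptyset$, points with a dense orbit are not vertices. They form a residual set, which has full harmonic measure because the boundary map is ergodic and recurrent \cite{DM}.
\end{proof}

\subsection{About the proofs of Theorems~\ref{th:nec} and~\ref{th:suf}}
\begin{itemize}
\item In the ``recurrent'' case (Section~\ref{s:rec}) we iterate the disks centered at the vertex of a cone and count their passages near critical points. At the first scale where the count is too large, almost all these passages are concentrated at the vertex. The iterate then looks like a high power, and it wraps the cone around a point of the Julia set. That deep returns to a critical point destroy porosity is an idea found in \cite[Lemma 6]{RL}, under a global hypothesis on the map. Here the cone itself provides the control.
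\item In the ``non-recurrent'' case (Section~\ref{s:nonrec}) Ma\~n\'e's theorem for rational maps \cite{Ma2} is not available, since recurrent critical orbits may approach $\partial U$ from outside. We work instead with the circle maps induced on the two sides of $\partial U$. The tools come from real dynamics: nice intervals, Poincar\'e neighborhoods with an error term as in \cite{dFdM}, and Ma\~n\'e's theorem for circle maps \cite{Ma1}.
\item In Section~\ref{s:arcs} we push small arcs forward with bounded degree, as in \cite{CJY}, and stop just before they reach the parabolic point.
\end{itemize}

\section{Classical and parabolic techniques}
\subsection{Notations}
From now on $f$ is a rational map of degree $D$ with Julia set $J$. We replace it by the return map, so that $f(U)=U$. We choose the coordinate so that $\infty\notin J$; then $f$ is holomorphic and Lipschitz near $J$. We write $\delta=\delta_U$, $\E=\E(U)$, and $d_U$ for the hyperbolic distance of $U$. The set of finite critical points is $\Crit$.

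Near each point $f$ is a power in a conformal chart. Hence there is $C_0\ge1$ such that
\begin{equation}\label{e:inj}
x\in E\cap J,\quad f|_E\text{ not injective}\quad\Longrightarrow\quad \dist(x,\Crit)\le C_0\diam E .
\end{equation}

\subsection{Distortion}
The Julia set is uniformly perfect \cite{MR}: there is $K>1$ such that
\begin{equation}\label{e:up}
J\cap\{r/K\le|z-x|\le r\}\neq\emptyset\qquad(x\in J,\ 0<r<\diam J).
\end{equation}
By \cite{BP}, the hyperbolic density of $U$ is then comparable to $1/\delta$ near $\partial U$. In particular, a hyperbolic ball of fixed radius about $z$ has diameter $O(\delta(z))$ as $z\to\partial U$.

A holomorphic function is \emph{$M$-valent} if it takes each value at most $M$ times.

\begin{lem}\label{l:val}
Let $h$ be $M$-valent on $B(y,2r)$ and put $\Delta=\diam h(B(y,r))$. For fixed $M$, the functions $\zeta\mapsto(h(y+r\zeta)-h(y))/\Delta$ form a normal family on $B(0,2)$ without constant limits. Moreover there is $\theta=\theta(M,\kappa)\in(0,1)$ such that:
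\begin{enumerate}
\item[(a)] $\diam h(Q)\ge\theta\Delta$ for every disk $Q\subset B(y,r)$ of radius at least $\kappa r/4$;
\item[(b)] the component of $h^{-1}(B(h(y),\theta\Delta))$ containing $y$ is relatively compact in $B(y,r)$, hence is mapped onto $B(h(y),\theta\Delta)$.
\end{enumerate}
\end{lem}
\begin{proof}
By Cartwright's theorem \cite[Chapter 2]{Ha}, an $M$-valent function on a disk is bounded on compact subsets in terms of $M$ and of its first $M+1$ Taylor coefficients. This gives normality. Every limit maps $\D$ to a set of diameter $1$. Both (a) and (b) follow by compactness; for (b), use a circle $|\zeta|=s<1$ on which the limit does not vanish.
\end{proof}

\subsection{The parabolic point}\label{s:par}
Assume that $U$ is parabolic. Then $f'(p)=1$, and there are $\nu\ge1$ attracting directions at $p$, which alternate with $\nu$ repelling ones. We use the following facts \cite[\S10]{Mil}.

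A closed sector at $p$ containing no repelling direction lies, near $p$, in a single Fatou component. Different attracting directions give different components. So $J$ approaches $p$ tangentially to the repelling directions. Orbits in $U$ tend to $p$ along the attracting direction which belongs to $U$.

Each repelling direction is the axis of a small sector contained in a \emph{repelling petal}. The petal is mapped conformally onto a right half-plane by a Fatou coordinate $\Phi(z)\sim\mathrm{const}\cdot(z-p)^{-\nu}$, and $\Phi\circ f^{-1}=\Phi+1$, where $f^{-1}$ is the local inverse at $p$.

The attracting Fatou coordinate shows that
\begin{equation}\label{e:step}
d_U(f^n(z),f^n(z'))\to0\quad\text{locally uniformly in }U\times U.
\end{equation}
This also holds in the attracting case.

\section{The ``recurrent'' case}\label{s:rec}
In this section $U$ is as in Theorem~\ref{th:nec}.

\subsection{Depth}
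Fix an orbit $\mathcal O\subset U$, with $\mathcal O=\{p\}$ in the attracting case. The \emph{depth} of $z\in U$ is $k(z)=d_U(z,\mathcal O)$.

\begin{lem}\label{l:depth}
\begin{enumerate}
\item[(a)] The depth is $1$-Lipschitz for $d_U$, it satisfies $k\circ f\le k$, and $k\circ f^n\to0$ locally uniformly.
\item[(b)] A set $\{k\le a\}$ can accumulate on $\partial U$ only at $p$. As $k(z)\to\infty$ we have $\delta(z)\to0$ and, in the parabolic case, $\delta(z)/|z-p|\to0$.
\item[(c)] For every $L>0$ and every neighborhood $O$ of $p$ there are $a_0,j_0$ such that $k(f^{j_0}(z))<k(z)-L$ whenever $z\notin O$ and $k(z)>a_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Assertion (a) follows from the Schwarz lemma and \eqref{e:step}.

In (b), only the last statement needs a proof. Suppose that $\delta(z)\ge\eta|z-p|$ with $\eta>0$ fixed and $z$ near $p$. Then $B(z,\delta(z)/2)$ contains a point whose direction from $p$ makes a definite angle with the repelling ones. This point lies in a fixed closed sector around the attracting direction of $U$. The depth is bounded near $p$ on that sector. Indeed, a wider sector lies in $U$ near $p$, and $\mathcal O$ tends to $p$ along the axis, the ratio of consecutive distances to $p$ tending to $1$.

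For (c), we first find a compact set $S\subset U$ which meets every geodesic from $U\setminus O$ to $\mathcal O$. In the attracting case take $S=\{p\}$. In the parabolic case let $\phi:\overline\D\to\overline U$ be the continuous extension of a Riemann map. By the Denjoy--Wolff theorem, $\phi^{-1}(\mathcal O)$ converges to a point $\zeta\in\partial\D$, and $\phi(\zeta)=p$. By continuity, $\phi^{-1}(U\setminus O)$ stays away from $\zeta$. This gives $S$.

Let $S'$ be the closed hyperbolic $(L+1)$-neighborhood of $S$. Choose $a_0$ and $j_0$ so that $k\le a_0$ and $k\circ f^{j_0}<1$ on $S'$. For $z$ as in (c), let $\xi$ be the first point of $S'$ on a shortest geodesic from $z$ to $\mathcal O$. Then $k(z)\ge d_U(z,\xi)+L+1$, while $k(f^{j_0}(z))<d_U(z,\xi)+1$.
\end{proof}

\begin{lem}\label{l:slow}
For every $L>0$ there is $\rho>0$ with the following property. Let $R,\eps>0$ and let $a$ be large enough. If $j\ge1$ and $a<k(f^j(w))\le k(w)\le a+L$, then:
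\begin{enumerate}
\item[(a)] no critical point $c\in\partial U$ has both $w$ and $f^j(w)$ in $B(c,\rho)$;
\item[(b)] $\diam f^j\big(B(w,R\delta(w))\big)\le\eps$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a small disk $O$ about $p$, away from the critical points of $\partial U$, with $O\Subset U$ in the attracting case. By Lemma~\ref{l:depth}(c), $f^i(w)\in O$ for $0\le i\le j-j_0$.

So if $w$ is close to a critical point $c\in\partial U$, then $j<j_0$. Since $c$ is not periodic, (a) holds for small $\rho$.

If $j\le j_0$, then (b) holds because $\delta(w)\to0$ as $a\to\infty$. Otherwise $U$ is parabolic, and the points $w,f(w),\dots,w'=f^{j-j_0}(w)$ lie in $O$. By Lemma~\ref{l:depth}(b), the ratio $\delta(w')/|w'-p|$ is as small as we wish. Hence, for a fixed $\eta>0$, the disk $B(w',\eta|w'-p|)$ lies in a repelling petal. The $(j-j_0)$-th iterate $G$ of the local inverse is univalent on this disk and sends $w'$ to $w$. The Schwarz lemma in $U$ gives $|G'(w')|\ge\delta(w)/(C\delta(w'))$, with $C$ independent of $w$ and $j$. By Koebe's one-quarter theorem,
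$$B(w,R\delta(w))\subset G\big(B(w',4CR\,\delta(w'))\big).$$
So $f^{j-j_0}(B(w,R\delta(w)))$ is as small as we wish, and only $j_0$ iterates remain.
\end{proof}

\subsection{Bounded valence along a cone}
Fix a $\kappa$-cone $\gamma$ with vertex $y\in\partial U$ and small diameter $r_0$. Put $y_j=f^j(y)$. For $0<r\le r_0$, let $z(r)=\gamma(t)$, where $t$ is the first time at which $\diam\gamma([0,t])=r$. Then
$$\kappa r\le\delta(z(r))\le|z(r)-y|\le r.$$
Set
$$r_m=2^{-m}r_0,\qquad B_m=B(y,r_m),\qquad z_m=z(r_m/2).$$
The part of $\gamma$ between $z_{m+1}$ and $z_m$ lies in $B_m$ and satisfies $\delta\ge\kappa r_m/4$. It can be covered by a bounded number of disks of bounded hyperbolic diameter. Hence
\begin{equation}\label{e:A}
d_U(z_m,z_{m+1})\le A=A(\kappa).
\end{equation}

\begin{lem}\label{l:zeros}
There is $N_1=N_1(\kappa,K)$ such that, for every $M$, some $\tau>0$ has the following property. Let $r\le r_0$, and let $h$ be an iterate of $f$ which is $M$-valent on $B(y,r)$, with $\diam h(B(y,r))<\diam J$. Then $h'$ has fewer than $N_1$ zeros in $B(y,\tau r)$, counted with multiplicity.
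\end{lem}
\begin{proof}
Take $N_1>\max(20\pi,10\log K)/\kappa$. Suppose that the statement fails for some $M$, with iterates $h_i$, radii $r_i'$ and $\tau_i\to0$. Rescale $B(y,r'_i)$ to $\D$ and normalize $h_i$ as in Lemma~\ref{l:val}. A subsequence converges to a non-constant function $H$ which vanishes at $0$ to some order $\mu>N_1$. Write $H=\chi^\mu$ with $\chi$ conformal near $0$, and fix a small $s>0$.

After a further extraction, the rescaled points $z(sr'_i)$ converge to some $\zeta_0$ with $\kappa s\le|\zeta_0|\le s$. For large $i$, the disk $Q=B(\zeta_0,\kappa s/2)$ lies in the rescaled copy of $U$. If $s$ is small, $\chi(Q)$ contains $B(u,\kappa|u|/4)$, where $u=\chi(\zeta_0)$. It therefore contains the points $ue^{w}$ with $|\operatorname{Re}w|,|\operatorname{Im}w|\le\kappa/20$. Since $\mu\kappa/20>\pi$, the open set $H(Q)$ contains a closed round annulus about $0$ whose radii have ratio $e^{\mu\kappa/10}>K$.

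By Hurwitz's theorem, the same holds for the normalized $h_i$ when $i$ is large. So $U$ contains such an annulus centered at $h_i(y)\in J$, with outer radius less than $\diam J$. This contradicts \eqref{e:up}.
\end{proof}

\begin{proposition}\label{p:val}
There are $M$ and $a\ge k(z_0)$ such that $f^n$ is $M$-valent on $B_m$ whenever $k(f^n(z_m))>a$.
\end{proposition}
\begin{proof}
\emph{Choice of the constants.} Put $N=N_1+2D$ and $M=D^N$. Let $\theta$ and $\tau$ be given by Lemmas~\ref{l:val} and~\ref{l:zeros}. The disk $B(z_m,\kappa r_m/4)\subset B_m$ has bounded hyperbolic diameter in $U$, and so do its iterates. By Lemma~\ref{l:val}(a) there is $R$ such that
\begin{equation}\label{e:R}
f^j(B_m)\subset B\big(f^j(z_m),R\,\delta(f^j(z_m))\big)
\end{equation}
whenever $f^j$ is $M$-valent on $B_{m-1}$ and $f^j(z_m)$ has large depth.

Put $C_1=4C_0/\theta$. Choose an integer $q$ with $2^{-q}C_1\le\min(\tau,1/2)$, and let $\rho$ be given by Lemma~\ref{l:slow} for $L=Aq$. Choose $\eps$ so small that:
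\begin{itemize}
\item $(C_0+1)\eps<\rho$;
\item every critical point within $C_0\eps$ of $\partial U$ lies on $\partial U$;
\item $\diam f(E)<\diam J$ for every set $E$ of diameter at most $\eps$ which meets $J$.
\end{itemize}
Finally choose $a$ so large that Lemma~\ref{l:slow} applies, that \eqref{e:R} applies and $2R\delta\le\eps$ at depths greater than $a$, and that $k(z_m)\le a$ for $m\le q$.

Let $n_m$ be the first $n\ge0$ such that $k(f^n(z_m))\le a$. Call $j<n_m$ a \emph{passage} of $B_m$ if $f$ is not injective on $f^j(B_m)$. We prove by induction on $m$ that
\begin{center}
$(\ast_m)$\quad $\diam f^j(B_m)\le\eps$ for $j<n_m$, and $B_m$ has at most $N$ passages.
\end{center}
This implies that $f^n$ is $M$-valent on $B_m$ for all $n\le n_m$, which proves the Proposition. For $m\le q$ we have $n_m=0$ and there is nothing to prove. Let $m>q$, and assume the claim for all smaller indices.

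\emph{The diameters.} Let $j<n_m$. If $j\le n_{m-1}$, use $(\ast_{m-1})$ and \eqref{e:R}. Otherwise put $w=f^{n_{m-1}}(z_m)$. By \eqref{e:A} we have $k(w)\le a+A$, and by \eqref{e:R} we have $f^{n_{m-1}}(B_m)\subset B(w,R\delta(w))$. Lemma~\ref{l:slow}(b) gives the bound.

\emph{The passages.} Put $n=n_{m-q}$. If $j$ is a passage of $B_m$, then by \eqref{e:inj} the point $f^j(z_m)$ is within $\rho$ of a critical point of $\partial U$. If moreover $j\ge n$, then $a<k(f^j(z_m))\le a+L$ by \eqref{e:A}. By Lemma~\ref{l:slow}(a), each critical point accounts for at most one passage $j\ge n$. So there are at most $2D-2$ of them.

Now let $j<n$ be a passage of $B_m$. Put $B'=B(y,C_1r_m)$. The disk of twice the radius lies in $B_{m-q}$, where $f^j$ is $M$-valent. By \eqref{e:inj} and the Schwarz lemma,
$$\dist(y_j,\Crit)\le C_0\diam f^j(B_m)\le\frac{2C_0}{C_1}\diam f^j(B')=\frac\theta2\diam f^j(B').$$
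By Lemma~\ref{l:val}(b), the function $f'\circ f^j$ vanishes somewhere in $B'$. Hence $(f^n)'=\prod_{j<n}f'\circ f^j$ has at least as many zeros in $B'$ as there are passages $j<n$. But $B'\subset B(y,\tau r_{m-q})$, and Lemma~\ref{l:zeros} applies to $f^n$ on $B_{m-q}$. So there are fewer than $N_1$ such passages, and $(\ast_m)$ follows.
\end{proof}

\subsection{Proof of Theorem~\ref{th:nec}}
Suppose that $e\in\omega(y)\cap\E$. Since $e\ne p$, there is $\eta>0$ such that $B(e,2\eta)$ is disjoint from $\{k\le a+A\}$.

Let $n$ be such that $y_n\in B(e,\eta)$. Since $f^n(z_m)\to y_n$ as $m\to\infty$, there is a first index $m$ with $k(f^n(z_m))>a$, and $m\ge1$. By \eqref{e:A} we have $k(f^n(z_m))\le a+A$, so $|f^n(z_m)-y_n|\ge\eta$. Hence $\diam f^n(B(y,r_m/2))\ge\eta$. Proposition~\ref{p:val} and Lemma~\ref{l:val}(b) now show that
\begin{equation}\label{e:semi}
\text{the component of $f^{-n}(B(y_n,\theta\eta))$ containing $y$ has degree at most $M$.}
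\end{equation}

Put $B=B(e,\theta\eta/2)$. We claim that for some $j$, the point $e$ lies in a component $W$ of $f^{-j}(B)$ of degree greater than $M$.

If $e$ is a recurrent critical point, it returns to every neighborhood of itself. Pulling back along such a return gives a new neighborhood of $e$ and at least doubles the degree. We start from $B$ and repeat.

If $e$ is parabolic, some iterate $g$ of $f$ fixes a component $\mathcal A$ of its immediate basin, with degree at least $2$. Take an attracting petal $P\subset\mathcal A\cap B$ with $g(P)\subset P$. Take a continuum in $\mathcal A$ which meets $P$ and contains $M+1$ points having the same image under some iterate of $g$. For large $i$, this continuum is mapped into $P$ by $g^i$. So it lies in the component of $g^{-i}(B)$ containing $P\cup\{e\}$. This proves the claim.

Choose $i$ with $y_i\in W$ and put $n=i+j$. Then $y_n\in B\subset B(y_n,\theta\eta)$. The component of $f^{-n}(B)$ containing $y$ is mapped onto $W$ by $f^i$, so its degree exceeds $M$. This contradicts \eqref{e:semi}.\qed

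\section{The ``non-recurrent'' case}\label{s:nonrec}
In the rest of the article $U$ and $Y$ are as in Theorem~\ref{th:suf}, and $X=\partial U$.

In a Riemann coordinate, $f|_U$ is a Blaschke product of degree $d\ge2$. By \eqref{e:step}, it has either an attracting fixed point in $\D$ or a parabolic point with two petals on $\partial\D$. In both cases its Julia set is the circle. So there is a homeomorphism
$$\beta:\R/\Z\to X,\qquad f(\beta(t))=\beta(dt),$$
with $\beta(0)=p$ in the parabolic case. In particular, all the iterated lifts to $X$ of a small arc are small. Periodic points of $X$ are repelling or parabolic, by the snail lemma \cite[Lemma 16.2]{Mil} applied to the local inverse and to an arc of $X$.

\subsection{Lenses}
Let $\Omega_1=U$ and $\Omega_2$ be the two complementary components of $X$, and let $\psi_i:\overline\D\to\overline\Omega_i$ be Riemann maps. For an open arc $I\subset X$, let $\ell(I)$ be the sum of the lengths of $\psi_1^{-1}(I)$ and $\psi_2^{-1}(I)$. For $z\notin X$, let $\hm(z,I)$ be the harmonic measure of $I$ from $z$, in the component containing $z$. For $0<t<1$, the \emph{lens}
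$$N_t(I)=I\cup\{z\notin X:\hm(z,I)>t\}$$
is a Jordan domain which meets $X$ along $I$. The diameter of $N_{1/4}(I)$ tends to $0$ with that of $I$.

A \emph{chain} is a sequence of open arcs $H_0,\dots,H_n$ of $X$ such that $f$ maps each $H_j$ homeomorphically onto $H_{j-1}$.

\begin{lem}\label{l:lens}
For every $\Sigma>0$ there is $s>0$ with the following property. Let $I_j\subset H_j$ $(0\le j\le n)$ be two chains. Assume that $H_1,\dots,H_n$ contain no critical point, that $\ell(H_j)\le s$ for all $j$, and that $\sum_{j<n}\ell(I_j)\le\Sigma$. Let $W_j$ be the component of $f^{-j}(N_{1/2}(I_0))$ containing $I_j$. Then $W_j\subset N_{1/4}(I_j)$ for all $j$. If $W_0\subset N_{3/4}(H_0)$, then also $W_n\subset N_{1/2}(H_n)$.
\end{lem}
\begin{proof}
Fix $r>0$ so small that the half-disks $\Delta=\psi_i(\D\cap B(\zeta,r))$, $\zeta\in\partial\D$, contain no critical value. We take $s\ll r$. For a given $j<n$ and a given side $i$, center $\Delta$ at a point of $H_j$.

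The local inverse of $f$ which sends $H_j$ to $H_{j+1}$ extends to a branch $G$ on $\Delta$. It preserves the sides of $X$, and $G(\Delta)$ avoids $X$ because $f(X)=X$. So $G(\Delta)\subset\Omega_i$. Let $(E,E')$ be either $(I_j,I_{j+1})$ or $(H_j,H_{j+1})$. By the maximum principle, $\hm(G(z),E')$ is at least the harmonic measure of $E$ from $z$ in $\Delta$.

Let $z\in N_{1/4}(I_j)\cap\Omega_i$. Then $1-|\psi_i^{-1}(z)|=O(\ell(I_j))$, so the curved side of $\Delta$ has harmonic measure $O(\ell(I_j))$ from $z$. On that side, $\hm(\cdot,E)=O(s)$. Therefore
$$\hm(G(z),E')\ge\hm(z,E)-Cs\,\ell(I_j),$$
where $C$ depends only on $r$. The branches on the two sides glue along $I_j$ to a holomorphic branch on $N_{1/4}(I_j)$. Choose $s$ so that $Cs\Sigma<1/4$, and sum the inequalities by induction on $j$.
\end{proof}

\subsection{Pullbacks stay small}
A \emph{backward orbit in $Y$} is a sequence $x_0,\dots,x_n\in Y$ with $f(x_j)=x_{j-1}$. The \emph{pullbacks} along it of a domain $W_0\ni x_0$ are the components $W_j\ni x_j$ of $f^{-j}(W_0)$.

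Fix $\eps>0$. Call $x\in Y$ \emph{stable} if it has a connected open neighborhood $W_0$ whose pullbacks, along all backward orbits in $Y$ starting in $W_0$, have diameter at most $\eps$.

\begin{proposition}\label{p:stable}
Every point of $Y\setminus\{p\}$ is stable.
\end{proposition}
\begin{proof}
The set $Z$ of points of $Y$ which are not stable is compact, and $f(Z)\subset Z$. Let $O$ be an open set containing $Z$. By compactness of $Y\setminus O$, there is $\rho=\rho(O)\le\eps$ such that, along any backward orbit in $Y$,
\begin{equation}\label{e:exit}
\diam W_{j-1}\le\rho,\quad x_j\notin O\quad\Longrightarrow\quad\diam W_i\le\eps\ \text{ for all }i\ge j.
\end{equation}
Write $x\succ x'$ if $x'$ lies in the closure of $\{f^n(x):n\ge1\}$. This relation is transitive.

\medskip\noindent\emph{Claim 1. If $x\in Z$, then $x\succ x$, or $c\succ x$ for some critical point $c\in Z$.}

Suppose not. We first construct two arcs $I\subset H$ around $x=\beta(t)$. Let $2\alpha>0$ be the distance from $t$ to $\{d^nt:n\ge1\}$ in $\R/\Z$, and choose $j_0$ with $d^{-j_0}\le\alpha$. Take a cycle of $f|_X$ on which the orbit of $x$ does not land, and let $Q_n$ be its preimage under $(f|_X)^n$.

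Let $O\supset Z$ be an open set at positive distance from $\Crit\setminus Z$. Choose an open arc $H\ni x$ so small that:
\begin{itemize}
\item $H\subset\beta((t-\alpha,t+\alpha))$, and $H$ avoids $Q_{j_0}$ and all points $f^n(c)$ with $c\in\Crit\cap Z$, $n\ge1$;
\item in any chain starting at $H_0=H$, each arc $H_j$ has diameter less than the distance from $O$ to $\Crit\setminus Z$, satisfies $\diam N_{1/4}(H_j)\le\rho(O)$, and satisfies $\ell(H_j)\le s$, where $s$ is given by Lemma~\ref{l:lens} for $\Sigma=4\pi$.
\end{itemize}
Thus an arc $H_j$ with $j\ge1$ which meets $O$ contains no critical point.

Let $I$ be the component of $X\setminus Q_n$ containing $x$, with $n$ so large that $W_0:=N_{1/2}(I)\subset N_{3/4}(H)$. An endpoint of $I$ never enters $H$ at a time $j\ge1$. Indeed, for $j\le n-j_0$ its angle is within $\alpha$ of $d^jt$, and afterwards it lies in $Q_{j_0}$. Consequently,
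\begin{equation}\label{e:nice}
\text{an arc $H_j$ with $j\ge1$ which meets $I$ is contained in $I$.}
\end{equation}

We show that all pullbacks of $W_0$ have diameter at most $\eps$, by induction on the length of the backward orbit $(x_i)$. Let $I_i\subset H_i$ be the lifts of $I\subset H$ containing $x_i$. Let $j$ be the first index $\ge1$ such that $x_j\notin O$ or $x_j\in I$, or the last index if there is none. By \eqref{e:nice}, the arcs $I_0,\dots,I_{j-1}$ are pairwise disjoint, so $\sum_{i<j}\ell(I_i)\le4\pi$. Lemma~\ref{l:lens} gives $\diam W_i\le\rho(O)$ for $i<j$, and also for $i=j$ if $x_j\in O$.

If $x_j\notin O$, we conclude by \eqref{e:exit}. If $x_j\in O\cap I$, then Lemma~\ref{l:lens} and \eqref{e:nice} give
$$W_j\subset N_{1/2}(H_j)\subset W_0,$$
and the induction hypothesis applies to $x_j,x_{j+1},\dots$. So $x$ is stable, a contradiction.

\medskip\noindent\emph{Claim 2. The set $\Lambda=Z\setminus\{p\}$ is compact, contains no critical point, and $f(\Lambda)=\Lambda$.}

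The critical points of $Y$ are not recurrent, so $\succ$ is a strict partial order on the finite set $\Crit\cap Z$. A maximal element would contradict Claim 1. Hence $Z$ contains no critical point. By Claim 1 again, every point of $Z$ is recurrent. In particular, $f(Z)=Z$ and no point of $\Lambda$ is mapped to $p$.

Suppose that points of $\Lambda$ tend to $p$. Their orbits move away from $p$ along $X$, and later come back arbitrarily close to $p$. To do so, they pass arbitrarily close to a preimage $p'\ne p$ of $p$ in $X$. Then some such $p'$ lies in $\Lambda$, which is impossible. So $\Lambda$ is compact.

\medskip\noindent\emph{Claim 3. The set $\Lambda$ is empty.}

By the reflection principle, the circle maps $g_i=\psi_i^{-1}\circ f\circ\psi_i$ are real-analytic with non-zero derivative near $\Lambda_i=\psi_i^{-1}(\Lambda)$.

A periodic point of $\Lambda$ is repelling for $f$, since $Y\cap\E=\emptyset$. Its multiplier for $g_i$ is at least $1$, since it is topologically repelling on the circle. If this multiplier were $1$, the holomorphic extension of $g_i$ would have an attracting petal, and by symmetry one meeting $\D$. This would give an orbit of $f$ in $\Omega_i$ converging to a repelling cycle, which is impossible.

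We now use Ma\~n\'e's theorem \cite[Theorem A]{Ma1}: for a $C^2$ circle map of degree at least $2$, a compact invariant set which contains no critical point, and all of whose periodic points are hyperbolic repelling, is uniformly expanding. We apply it to $\Lambda_i$, after smoothing $g_i$ away from $\Lambda_i$. It yields a neighborhood $O_1$ of $\Lambda$, at positive distance from $\Crit\cup\{p\}$, and a constant $\Sigma$ with the following property. Along any backward orbit staying in $O_1$, the lifts $I_j$ of a small enough arc shrink exponentially, with $\sum\ell(I_j)\le\Sigma$.

Let $O_2$ be a neighborhood of $p$ with $f(O_2)\cap O_1=\emptyset$, and put $O=O_1\cup O_2$. A backward orbit starting in $O_1$ leaves $O$ at the first time it leaves $O_1$. Let $I$ be a small arc around a point $x\in\Lambda$. By Lemma~\ref{l:lens} with $H_j=I_j$, the pullbacks of $N_{1/2}(I)$ have diameter at most $\rho(O)$ before that time. By \eqref{e:exit} they have diameter at most $\eps$ afterwards. So $x$ is stable, a contradiction.
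\end{proof}

\begin{corollary}\label{c:deg}
Let $Y'\subset Y\setminus\{p\}$ be compact and let $\eps>0$ be small. There is $r>0$ such that, along every backward orbit in $Y$ with $x_0\in Y'$, the pullbacks of $B(x_0,r)$ are topological disks of diameter at most $\eps$ and of degree at most $D^{2D}$.
\end{corollary}
\begin{proof}
The bound on the diameters follows from Proposition~\ref{p:stable} and compactness. For small $\eps$, each pullback contains at most one critical point, and this point lies in $Y$. So the pullbacks are disks, by the Riemann--Hurwitz formula. A critical point $c\in Y$ is not recurrent, so we may assume that $|f^n(c)-c|>\eps$ for all $n\ge1$. Then $c$ lies in at most one of the pullbacks along a given backward orbit.
\end{proof}

\section{Proof of Theorem~\ref{th:suf}}\label{s:arcs}
For a closed arc $I\subset\partial V$ with endpoints $a\neq b$, put
$$\sigma(I)=\frac{|a-b|}{\diam I},\qquad\sigma_V(I)=\inf_\alpha\frac{\diam\alpha}{\diam I},$$
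where $\alpha$ runs over the paths joining $a$ to $b$ through $V$. Thus $\sigma_V\ge\sigma$.

For an arc $I\subset X$, let $|I|$ be the length of $\beta^{-1}(I)$. In the parabolic case let $\|I\|$ be the distance from $\beta^{-1}(I)$ to $0$ in $\R/\Z$. In the attracting case put $\|I\|=1$. We say that $I$ is \emph{$\eta$-large} if $|I|\ge\eta\|I\|$.

\subsection{Arcs near the parabolic point}
\begin{lem}\label{l:large}
Let $V$ and $F$ be as in Theorem~\ref{th:suf} and let $\eta>0$. Let $I_i\subset\partial V$ be arcs shrinking to a point $y$, such that $F(I_i)$ is $\eta$-large. Then $\liminf\sigma_V(I_i)>0$. If $y$ is not a cusp, then $\liminf\sigma(I_i)>0$.
\end{lem}
\begin{proof}
Necessarily $U$ is parabolic and $F(y)=p$. Let $m$ be the local degree of $F$ at $y$, and put $\mu=m\nu$. The point $y$ is a cusp exactly when $\mu=1$.

In Riemann coordinates $F:V\to U$ is a Blaschke product, so $F:\overline V\to\overline U$ is a homeomorphism near $y$. Parametrize the two sides of $y$ in $\partial V$ by $\Gamma_\pm(s)$, with $s$ large, so that $F(\Gamma_\pm(s))=\beta(\pm d^{-s})$. Each of these two image arcs lies in one repelling petal, with Fatou coordinate $\Phi_\pm$. The curves $u_\pm=\Phi_\pm\circ F\circ\Gamma_\pm$ are injective and satisfy $u_\pm(s+1)=u_\pm(s)+1$. Hence $u_\pm(s)=s+O(1)$, and
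\begin{equation}\label{e:asym}
\Gamma_\pm(s)-y\sim c_\pm s^{-1/\mu},\qquad c_\pm\ne0.
\end{equation}
After extraction, we are in one of the following two cases.

\emph{The arcs do not contain $y$.} Write $I_i=\Gamma([s,s'])$ with $s<s'$, dropping the sign. Largeness gives $s'-s\ge\log_d(1+\eta)$. By periodicity and injectivity of $u$,
$$\diam u([s,s'])\le C|u(s')-u(s)|.$$
If $s'/s$ stays away from $1$, the bound on $\sigma(I_i)$ follows from \eqref{e:asym}. If $s'/s\to1$, then $u([s,s'])\subset B(s,o(s))$. The relevant branch of $(\Phi\circ F)^{-1}$ is univalent on $B(s,s/2)$, and Koebe's theorem transfers the above inequality to $I_i$.

\emph{The arcs contain $y$.} Let $a,b$ be the endpoints. By \eqref{e:asym}, $\diam I_i$ is comparable to $\max(|a-y|,|b-y|)$, so we may assume that $a,b\ne y$. Lift the attracting axis of $U$ to an arc in $V$ ending at $y$, and extend this arc to a crosscut of $V$. Its tangent direction at $y$ differs from $\arg c_\pm$. So its distances to $a$ and $b$ are comparable to $|a-y|$ and $|b-y|$. Every path from $a$ to $b$ through $V$ meets the crosscut. This bounds $\sigma_V(I_i)$ from below.

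To bound $\sigma(I_i)$ when $\mu\ge2$, it suffices to check that $\arg c_+\neq\arg c_-$. If these were equal, $V$ would contain a small disk about $y$ minus an arbitrarily thin sector. For $m\ge2$ this contradicts the injectivity of $F$ on $V$ near $y$. For $m=1$ and $\nu\ge2$ it would put two attracting directions in $U$.
\end{proof}

At a cusp we have $\mu=1$ and $c_+=c_-$ in \eqref{e:asym}. So $|\Gamma_+(s)-\Gamma_-(s)|=o(1/s)$, whereas both arcs between these two points have diameter at least $\mathrm{const}/s$. This proves assertion 3 of Theorem~\ref{th:suf}.

\subsection{All small arcs}
\begin{proposition}\label{p:arcs}
Let $I_i\subset\partial V$ be arcs meeting $F^{-1}(Y)$, with $\diam I_i\to0$. Then $\liminf\sigma_V(I_i)>0$. If $V$ has no cusp, then $\liminf\sigma(I_i)>0$.
\end{proposition}
\begin{proof}
Suppose first that $V$ has no cusp. Then every cusp of $U$ is a critical value of $F$, so there are finitely many. Choose $l\ge1$ such that $f^{l-1}$ maps all of them to $p$. If $V$ has a cusp, take $l=1$.

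Let $Y'=Y$ in the attracting case. In the parabolic case, let $Y'$ be the set of points of $Y$ whose angle is at distance at least $1/(4d^l)$ from $0$. Let $r$ be given by Corollary~\ref{c:deg}, with $\eps$ so small that the preimages under $F$ of the pullbacks are also unions of disks. Choose $\eta<1/(2d)$ such that $|I|<\eta$ implies $\diam I<r/2$.

Let $n_i$ be the first $n\ge0$ such that $f^n(F(I_i))$ is $\eta$-large. Up to that time, the iterates are injective on $I_i$. It suffices to find a subsequence along which the conclusion holds. If $n_i=n$ along a subsequence, apply Lemma~\ref{l:large} to $f^n\circ F$. So assume that $n_i\to\infty$, and put
$$G_i=f^{n_i-l}\circ F,\qquad E_i=G_i(I_i).$$
Then $|E_i|<\eta$.

In the parabolic case, an arc $I$ which is not $\eta$-large and has $\|I\|\le1/(4d)$ satisfies $|f(I)|/\|f(I)\|=|I|/\|I\|$. So its image is not $\eta$-large either. Hence
\begin{equation}\label{e:away}
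\|f^{l-1}(E_i)\|>1/(4d),\qquad\text{and so}\qquad\|E_i\|>1/(4d^l).
\end{equation}

\emph{The conclusion holds for the arcs $E_i$.} If $\diam E_i$ is bounded below, so is the distance between the endpoints, because $|E_i|<1/2$. Otherwise we may assume that $E_i$ shrinks to a point $x$. We apply Lemma~\ref{l:large} to $U$ and $f^l$. It bounds $\sigma_U(E_i)$ from below. If $V$ has no cusp, then $x$ is not a cusp of $U$, since $f^{l-1}(x)\ne p$ by \eqref{e:away}. In that case the Lemma also bounds $\sigma(E_i)$.

\emph{Transfer to the arcs $I_i$.} Pick $x_i\in I_i\cap F^{-1}(Y)$; then $G_i(x_i)\in Y'$. Let $D_i=B(G_i(x_i),2\diam E_i)$, and let $W_i$ be the component of $G_i^{-1}(D_i)$ containing $I_i$. By Corollary~\ref{c:deg}, $W_i$ is a topological disk and $G_i:W_i\to D_i$ has degree at most $M=D^{2D}\deg F$.

A Blaschke product of degree at most $M$ has modulus at most $1/2$ only within pseudo-hyperbolic distance $2^{-1/M}$ of its zeros. Since $I_i$ is connected, it therefore has bounded hyperbolic diameter in $W_i$. By Koebe's theorem, $W_i$ contains the disk $B(a,\diam I_i/C)$ for every $a\in I_i$, with $C$ independent of $i$.

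Let $\alpha$ be a path joining the endpoints of $I_i$, with $\diam\alpha=t\diam I_i$ and $t<1/(2C)$. The Schwarz lemma on the disk above gives $\diam G_i(\alpha)\le C't\diam E_i$. The path $G_i(\alpha)$ joins the endpoints of $E_i$, and it runs through $U$ if $\alpha$ runs through $V$. So $\sigma(I_i)\to0$ would imply $\sigma(E_i)\to0$, and $\sigma_V(I_i)\to0$ would imply $\sigma_U(E_i)\to0$.
\end{proof}

\subsection{End of the proof}
Assertion 2 of Theorem~\ref{th:suf} is contained in Proposition~\ref{p:arcs}. The Proposition also gives $\sigma_0>0$ such that $\sigma_V(I)\ge\sigma_0$ for every small enough arc $I\subset\partial V$ meeting $F^{-1}(Y)$.

Let $\phi:\overline\D\to\overline V$ be a Riemann map, and let $\zeta\in\partial\D$ be such that $F(\phi(\zeta))\in Y$. Let $w=t\zeta$, with $t$ close to $1$. The two arcs $\{\zeta e^{\pm is}:1-t\le s\le2(1-t)\}$ have harmonic measure from $w$ bounded below by an absolute constant. By \cite[Corollary 4.18]{Po}, each of them is joined to $w$ by a hyperbolic geodesic whose image under $\phi$ has length at most $C\delta_V(\phi(w))$, with $C$ an absolute constant.

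These two images form a crosscut $\alpha$ of $V$, which cuts off a small arc $I\ni\phi(\zeta)$. The tail $\phi([t,1]\zeta)$ lies in the closed Jordan domain bounded by $\alpha\cup I$. Therefore
$$\diam\phi([t,1]\zeta)\le\diam\alpha+\diam I\le2C(1+1/\sigma_0)\,\delta_V(\phi(w)).$$
For $t$ not close to $1$, such an inequality holds by compactness. So the geodesics from the points $\phi(\zeta)$ to $\phi(0)$ are $\kappa$-cones, with $\kappa$ independent of $\zeta$. This proves assertion 1.\qed

\end{document}
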